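\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bx}{\mathbf x}
\newcommand{\by}{\mathbf y}
\newcommand{\ind}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1.}}
\DeclareMathOperator{\cof}{cof}

\begin{document}
\title{Finite energy solutions to radially symmetric elastodynamics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For the equations of three-dimensional nonlinear elastodynamics in a ball, we construct global weak solutions from radially symmetric initial data of arbitrary finite energy. The center of the ball is included, and the Jacobian of the motion stays positive. The result covers compressible neo-Hookean and Mooney--Rivlin materials, among them the Ciarlet--Geymonat model. The stored energy of these materials blows up under compression and does not dominate the stress, and no pointwise bounds on solutions are known. We work with the energy bound alone. Testing the momentum balance with potentials of suitable entropies rules out concentration of the pressure. A sign in the entropy production rules out concentration of the hoop stress. Finally, we show that the Young measure of a variational time discretization, whose support may be unbounded, is a Dirac mass.
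\end{abstract}

\section{Introduction}

This paper concerns the existence, for all times and for large data, of motions of a compressible hyperelastic body. Smooth motions break down in finite time, even under radial symmetry \cite{John}, so weak solutions are needed. Their existence theory has remained essentially one-dimensional, and the multidimensional problem is on Ball's list of open problems in elasticity \cite{Ball2}. We solve it here in the radial case, for a standard class of materials.

Two features cause difficulty. Waves focus at the center, and no invariant region is available. Moreover, a realistic stored energy becomes infinite as the Jacobian tends to zero, and the stress blows up faster than the energy. Our starting point is the {\em finite energy method} that LeFloch and Westdickenberg \cite{LW} introduced for the isentropic Euler equations with geometric effects.

Let $B\subset\R^3$ be the unit ball. A motion $\by(t,\bx)$ of a body of unit reference density satisfies
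\begin{equation}\label{elas}
\partial_t^2\by=\operatorname{div}DW(\nabla\by)\qquad\text{in }(0,\infty)\times B .
\end{equation}
We consider {\em Hadamard materials},
\begin{equation}\label{W}
W(F)=a|F|^2+b|\cof F|^2+h(\det F),\qquad a>0,\quad b\ge0 .
\end{equation}
The function $h\in C^3(0,\infty)$ is assumed to satisfy, for some $\gamma\ge1$ and $C>0$,
\begin{equation}\label{hyp}
\begin{gathered}
h''>0,\qquad h'''<0,\qquad h(J)\ge-C\log(2+J),\\
C^{-1}\le-J^{\gamma+2}h'''(J)\le C\quad(J\le1),\qquad -h'''(J)\le C\quad(J\ge1).
\end{gathered}
\end{equation}
Thus $W$ is frame-indifferent and polyconvex, and $h$ blows up at zero like $J^{1-\gamma}$, or like $-\log J$ if $\gamma=1$. Examples are $h=c_1J^{-p}$ with $p>0$, and the function $h=c_2J^2-c_1\log J$ of Ciarlet and Geymonat \cite{CG}, where $c_1>0$ and $c_2\ge0$. Any affine function with nonnegative slope may be added to these, and any affine function at all if $c_2>0$.

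A radial motion has the form $\by=w(t,r)\bx/r$ with $r=|\bx|$. We put
\[
u=w_t,\qquad v=w_r,\qquad \lambda=w/r,\qquad J=v\lambda^2 .
\]
The stored energy, the radial stress and the wave speed are given by
\begin{gather*}
e(v,\lambda)=a(v^2+2\lambda^2)+b(\lambda^4+2v^2\lambda^2)+h(J),\\
\sigma=e_v=(2a+4b\lambda^2)v+\lambda^2h'(J),\qquad
c^2=\sigma_v=2a+4b\lambda^2+\lambda^4h''(J).
\end{gather*}
The hoop stress is $e_\lambda/2$, and \eqref{elas} becomes
\begin{equation}\label{rad}
v_t=u_r,\qquad r^2u_t=(r^2\sigma)_r-re_\lambda .
\end{equation}
The condition $h'''<0$ says that this system is genuinely nonlinear.

We prescribe radial initial data $\by_0=w_0\bx/r$ and $\by_1=u_0\bx/r$, with $w_0$ absolutely continuous and
\begin{equation}\label{data}
w_0(0)=0,\qquad w_0'>0\ \text{a.e.},\qquad
E_0:=\int_0^1\big(\tfrac12u_0^2+e(w_0',w_0/r)\big)r^2\,dr<\infty .
\end{equation}
The boundary of the ball is held fixed.

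\begin{definition}\label{def}
A radial map $\by\in L^\infty(0,\infty;H^1(B))$ with $\by_t\in L^\infty(0,\infty;L^2(B))$ is a finite energy solution if the following holds.
\begin{enumerate}
\item We have $w\ge0$ and $w_r>0$ a.e., and $\by=\by_0$ at $t=0$ and on $\partial B$.
\item The stress $DW(\nabla\by)$ lies in $L^1((0,T)\times B)$ for every $T$. For all $\Phi\in C^1_c([0,\infty)\times B;\R^3)$, radial or not,
\[
\iint\big(\by_t\cdot\Phi_t-DW(\nabla\by):\nabla\Phi\big)\,d\bx\,dt+\int\by_1\cdot\Phi(0,\cdot)\,d\bx=0 .
\]
\item For a.e.\ $t$ we have $\int_0^1(\frac12u^2+e)r^2\,dr\le E_0$.
\item In every open subset of $(0,\infty)\times(0,1)$ on which $u$, $v$ and $1/v$ are essentially bounded,
\begin{equation}\label{locen}
\partial_t\big(r^2(\tfrac12u^2+e)\big)-\partial_r(r^2\sigma u)\le0 .
\end{equation}
\end{enumerate}
\end{definition}

By the first condition, $\by(t,\cdot)$ is injective and orientation preserving. The last one is the entropy condition for shocks. Our main result is the following.

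\begin{theorem}[Global existence]\label{main}
Assume \eqref{W} and \eqref{hyp}. For all data satisfying \eqref{data}, the system \eqref{elas} has a finite energy solution. If $b>0$, or if $h(J)/J\to\infty$ as $J\to\infty$, this solution has no cavity: $w(t,0+)=0$ for a.e.\ $t$.
\end{theorem}

We do not claim uniqueness; cavitation is known to destroy it for some of these materials \cite{PS}. We also do not obtain \eqref{locen} near points where the solution is unbounded, since the energy flux might concentrate there.

In three dimensions, smooth solutions exist locally in time \cite{HKM}, and globally for small data under a null condition \cite{Agemi,Sideris}. For large data, Demoulini, Stuart and Tzavaras \cite{DST2} obtained measure-valued solutions for polyconvex energies that stay finite at $\det F=0$. The closest earlier work is that of Miroshnikov and Tzavaras \cite{MT}, who constructed a variational scheme for radial motions that dissipates energy and preserves positivity of the Jacobian. They did not prove convergence to a weak solution. Special self-similar weak solutions were found in \cite{PS}. We know of no earlier existence theorem for weak solutions of \eqref{rad} with general large data.

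In one dimension, weak solutions were obtained through compensated compactness \cite{Murat,Tartar} by DiPerna \cite{DiP}, in an $L^p$ setting by Lin \cite{Lin} and Shearer \cite{Shearer}, and by time discretization in \cite{DST1}. For spherically symmetric gases, the method of \cite{LW} was developed further in \cite{CP,CW,Schrecker}. Those papers use explicit entropy kernels, which \eqref{rad} does not have. In addition, the constitutive law in \eqref{rad} depends on the unknown $\lambda$.

The proof has two parts. In Section~\ref{S2} we construct approximate solutions and show that their stresses do not concentrate. The key idea, taken from \cite{LW}, is to gain integrability by testing the momentum balance with the potential of a conserved density. We apply it first with the deformation itself, and then with entropies that detect only extreme states. In Section~\ref{S3} we show that the Young measure is a Dirac mass. There we use the cyclic identity of \cite{CL,LW}, which goes back to the analysis in \cite{LPS}.

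We write $f\lesssim g$ for $f\le Cg$, and $f\approx g$ if also $g\lesssim f$. The symbol $\av{\cdot}$ denotes integration against a Young measure.

\section{Weak compactness of approximate motions}\label{S2}

After adding a constant to $h$, we may assume that
\[
e\gtrsim1+v^2+\lambda^2+b(\lambda^4+v^2\lambda^2)+|h(J)| .
\]
Put $P=v^{-\gamma}$ and $\Theta=1+v^2+v^{1-\gamma}$. For $\lambda$ in a compact interval $I\subset(0,\infty)$, assumption \eqref{hyp} gives
\begin{equation}\label{basic}
\begin{gathered}
c^2\approx1+v^{-\gamma-1},\qquad |\sigma|\lesssim v+P,\qquad -\sigma\gtrsim P\ \text{ for small }v,\\
|e_\lambda|+|e_{\lambda\lambda}|\lesssim\Theta\lesssim e .
\end{gathered}
\end{equation}

\subsection{Variational approximate solutions}

Fix $\delta\in(0,\frac14)$ and a time step $\tau$. We freeze the motion on $(0,\delta]$ and use the implicit Euler scheme on $(\delta,1)$, as \cite{DST1} does in one dimension. Starting from $(w^0,u^0)=(w_0,u_0)$, let $w^n$ minimize
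\begin{equation}\label{min}
\int_\delta^1\Big(\frac{|w-w^{n-1}-\tau u^{n-1}|^2}{2\tau^2}+e(w_r,w/r)\Big)r^2\,dr
\end{equation}
among all $w\in H^1(\delta,1)$ with $w_r>0$ a.e.\ that agree with $w_0$ at both endpoints. Write $\Delta f^n=f^n-f^{n-1}$, and put $u^n=\Delta w^n/\tau$ and $U^n=(v^n,u^n)$. The energy and the dissipation are
\begin{gather*}
E^n=\int_\delta^1\big(\tfrac12(u^n)^2+e(v^n,\lambda^n)\big)r^2\,dr,\qquad D_n=\int_\delta^1d^n\,r^2\,dr,\\
d^n=\tfrac12|\Delta u^n|^2+e(v^{n-1},\lambda^n)-e(v^n,\lambda^n)+\sigma^n\Delta v^n .
\end{gather*}
Since $c^2\ge2a$, we have $d^n\gtrsim|\Delta U^n|^2$.

\begin{lemma}\label{scheme}
Minimizers exist. For $n\ge1$ the functions $u^n,v^n,\sigma^n$ belong to $W^{1,1}(\delta,1)$, $v^n$ is bounded away from zero, and
\begin{equation}\label{EL}
\Delta v^n=\tau u^n_r,\qquad r^2\Delta u^n=\tau\big((r^2\sigma^n)_r-re^n_\lambda\big).
\end{equation}
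For each $\delta$ there is $\tau\in(0,\delta)$ such that
\begin{equation}\label{energy}
E^n+\tfrac12\sum_{i\le n}D_i\le E_0+\delta\qquad\text{whenever }n\tau\le1/\delta .
\end{equation}
\end{lemma}

\begin{proof}
In this proof constants depend on $\delta$. By monotonicity, every competitor satisfies $w_0(\delta)\le\lambda\le w_0(1)/\delta$, so \eqref{basic} applies.

\step1 The integrand is coercive, convex in $v$, and tends to $\infty$ as $v\to0$. Hence a minimizer exists. Let $A_k=\{1/k\le v^n\le k\}$. If $\varphi$ is Lipschitz, vanishes at both endpoints, and has $\varphi_r=0$ outside $A_k$, then $w^n+\eps\varphi$ is admissible for small $\eps$. By \eqref{basic} we may differentiate \eqref{min} in $\eps$. It follows that
\[
r^2\sigma^n-\int_\delta^r\big(s^2\Delta u^n/\tau+se_\lambda^n\big)\,ds
\]
is a.e.\ constant on each $A_k$, and so on $(\delta,1)$. This gives \eqref{EL} and $\sigma^n\in W^{1,1}$. As $\sigma(\cdot,\lambda)$ increases from $-\infty$ to $\infty$, the stretch $v^n$ is a $C^1$ function of $(\sigma^n,\lambda^n)$, which proves the claims about $v^n$.

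\step2 Let $\mathcal B=e(v',\lambda)-e(v,\lambda)-\sigma(v,\lambda)(v'-v)$. We claim that
\begin{equation}\label{breg}
|e_\lambda(v',\lambda)-e_\lambda(v,\lambda)|^2\lesssim\mathcal B\,\big(\Theta(v)+\Theta(v')\big).
\end{equation}
If $\frac12\le v'/v\le2$, this follows from $\mathcal B\approx c^2|v'-v|^2$ and $|e_{\lambda v}|^2\lesssim(v+P)^2\lesssim c^2\Theta$. Otherwise we use that $\mathcal B$ is the integral of $c^2(s)|v'-s|$ between $v$ and $v'$. Then \eqref{basic} gives $\mathcal B\gtrsim\Theta(v)+\Theta(v')$, and \eqref{breg} follows from $|e_\lambda|\lesssim\Theta$.

\step3 Suppose that $E^{n-1}\le E_0+1$. Comparing $w^n$ with $w^{n-1}$ in \eqref{min} shows that $E^n\lesssim1$. Testing \eqref{EL} with $u^n$ gives
\[
\Delta E^n+D_n=\int_\delta^1\Big(e(v^{n-1},\lambda^n)-e(v^{n-1},\lambda^{n-1})-e_\lambda(v^n,\lambda^n)\Delta\lambda^n\Big)r^2\,dr .
\]
By \eqref{basic} and \eqref{breg}, the right-hand side is at most $C\|\Delta w^n\|_\infty D_n^{1/2}+C\|\Delta w^n\|_\infty^2$. Also $\|\Delta w^n\|_\infty^2\le2\|\Delta w^n\|_2\|\Delta v^n\|_2\lesssim\tau D_n^{1/2}$. Young's inequality now yields
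\[
\Delta E^n+D_n\le C\big(\tau^{1/4}D_n+\tau^{5/4}\big),
\]
and \eqref{energy} follows by induction if $\tau$ is small.
\end{proof}

We fix such a $\tau=\tau(\delta)$ and let $\delta\to0$ along a sequence. The approximate solution takes the value of step $n$ on $((n-1)\tau,n\tau]$, and we usually omit the index $\delta$. We write $f^\tau(t)=f(t-\tau)$ and $\partial^\tau f=(f-f^\tau)/\tau$. From now on constants are independent of $\delta$. In local estimates they may depend on a compact subset of $(0,\infty)\times(0,1)$.

\subsection{Integrability of the stress}

The quantity $\lambda^3$ is the mean of $J$ over the ball of radius $r$. Jensen's inequality therefore gives
\begin{equation}\label{jensen}
h(\lambda^3)\lesssim r^{-3}.
\end{equation}
Since also $w\le w_0(1)$, the function $\lambda$ stays locally in a fixed compact interval $I\subset(0,\infty)$.

\begin{proposition}\label{stress}
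For every $T>0$ and all small $\delta$,
\[
\int_0^T\!\!\int_{2\delta}^1\big(|\sigma|+|e_\lambda|\big)r^2\,dr\,dt\le C_T .
\]
In particular, $P$ is bounded in $L^1_\loc$.
\end{proposition}

\begin{proof}
Write $\sigma=\sigma^+-\lambda^2(h')_-$ and $e_\lambda=e_\lambda^+-2v\lambda(h')_-$, so that $\sigma^+,e_\lambda^+\ge0$.

\step1 We have $|Jh'(J)|\lesssim1+|h(J)|$. Near zero this follows from \eqref{hyp}, and for large $J$ from the monotonicity and concavity of $h'$. Hence $|v\sigma|+|\lambda e_\lambda|+\lambda e_\lambda^+\lesssim e$. We claim that also
\[
\sigma^++e_\lambda^+\lesssim e+r^{-5/2}.
\]
The terms containing $a$ and $b$ are bounded by $Ce$. So is $v\lambda(h')_+$: for $\lambda\ge1$ it is at most $|Jh'|$, and for $\lambda\le1$ we have $(h')_+\lesssim1+v$. The same bound holds for $\lambda^2(h')_+$ unless $v\le1\le\lambda$. In that case $J\le\lambda^3$ and $h'(\lambda^3)_+\lesssim\lambda^3$, so \eqref{jensen} gives
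\[
\lambda^2h'(J)_+\lesssim\big(\lambda^3h'(\lambda^3)_+\big)^{5/6}\lesssim r^{-5/2}.
\]

\step2 Let $L(r)$ be the affine function that agrees with $w_0$ at $\delta$ and $1$. Test \eqref{EL} with $L-w^n$ and sum over $n$. After a summation by parts, the inertial term is bounded by the energy. By Step 1,
\[
\Big|\int_0^T\!\!\int_\delta^1\big(\sigma L'+e_\lambda L/r\big)r^2\,dr\,dt\Big|\le C_T
\]
when $T$ is a multiple of $\tau$. Here $L'\approx1$ and $0\le L/r\le\lambda+L'$, and $L/r\ge L'/2$ for $r\ge2\delta$. The contributions of $\sigma^+$ and $e_\lambda^+$ are bounded by Step 1. The remaining terms have one sign, so they are bounded as well.
\end{proof}

We record some consequences. By \eqref{energy} and the Arzel\`a--Ascoli theorem, a subsequence of $w^\delta$ converges uniformly on compact subsets of $[0,\infty)\times(0,1]$. Moreover, $U-U^\tau\to0$ in $L^2_\loc$. Since $h(0+)=\infty$, the states $U$ are locally tight in $(0,\infty)\times\R$, uniformly in time. A further subsequence thus generates a Young measure $\nu_{(t,r)}$ of probability measures on $(0,\infty)\times\R$, with
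\begin{equation}\label{moments}
\av{u^2+v^2+P}\in L^1_\loc .
\end{equation}
Finally, \eqref{EL} and Sobolev's inequality give, with norms taken over a compact interval in $r$ and sums over bounded times,
\begin{equation}\label{sup}
\sum_n\tau\|u^n\|_\infty^2\lesssim1+\sum_nD_n^{1/2}\lesssim\tau^{-1/2},\qquad
\tau\|\sigma^n\|_\infty\lesssim D_n^{1/2}+\tau\big(1+\|\sigma^n\|_1\big).
\end{equation}

\subsection{Entropies and their production}

An {\em entropy pair} is a solution $(\eta,q)(v,u,\lambda)$ of
\begin{equation}\label{pair}
\eta_v=-q_u,\qquad q_v=-c^2\eta_u .
\end{equation}
We regard \eqref{pair} as a linear hyperbolic system with evolution variable $v$. Given $v_1>0$ and smooth functions $\psi,\omega$, the pair {\em generated} by $(\psi,\omega)$ at $v_1$ is the solution with $(\eta,q)=(\psi(u),\omega(u))$ on $v=v_1$. It is $C^2$ in $(v,u)$, and its $u$-derivatives of all orders are $C^1$ in $\lambda$. We always assume that
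\[
M_1=\|\psi'\|_\infty+\|\omega\|_\infty+\|\omega'\|_\infty\qquad\text{and}\qquad M_2=\|\psi''\|_\infty+\|\omega''\|_\infty
\]
are finite. Constants may depend on $v_1$ and $I$.

Put $\xi=\int_v^{v_1}c\,ds$, which ranges over $\R$ and increases under compression. Let
\[
\beta=\frac{c_\xi}{2c}=-\frac{\lambda^6h'''}{4c^3},\qquad X_\pm=\eta\pm\frac qc .
\]
By \eqref{hyp}, $\beta$ is positive and bounded. The system \eqref{pair} is equivalent to
\begin{equation}\label{X}
(\partial_\xi\mp\partial_u)X_\pm=\beta(X_\mp-X_\pm).
\end{equation}
As $v\to\infty$, the functions $h''$ and $c$ decrease to limits $h_\infty\ge0$ and $c_\infty(\lambda)>0$, where $c_\infty^2=2a+4b\lambda^2+h_\infty\lambda^4$. Put $m=c_\infty'/c_\infty$. Either $m\equiv0$ or $m>0$ everywhere. Integration along the characteristics of \eqref{X} gives the following facts.
\begin{enumerate}
\item[(a)] The solution at $(v,u)$ depends only on the data on $[u-|\xi|,u+|\xi|]$.
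\item[(b)] For $v\le v_1$, the values $X_\pm$ remain in the convex hull of their values at $v_1$. For $v\ge v_1$, they remain within $\eps_1\|X(v_1)\|_\infty$ of this hull, where $\eps_1=\sup_{\lambda\in I}c(v_1,\lambda)/c_\infty(\lambda)-1$. Note that $\eps_1\to0$ as $v_1\to\infty$.
\item[(c)] If a term $f$ is added to the second equation in \eqref{pair}, then
\[
\|X(v)\|_\infty\lesssim\|X(v_1)\|_\infty+\Big|\int_{v_1}^v\|f(s)\|_\inft/c\,ds\Big| .
\]
\end{enumerate}
In (c), and below, $\|f(s)\|_{\inft}$ stands for the supremum in $u$.\providecommand{\inft}{\infty}
Derivatives in $u$ of an entropy pair are again entropy pairs. Hence
\begin{equation}\label{first}
|\eta_u|+|q_u|/c\lesssim M_1,\qquad |q|\lesssim M_1(v+P).
\end{equation}
The Hessian of $\eta$ in $(v,u)$ is the quadratic form
\begin{equation}\label{hess}
\tfrac12\partial_u^2X_+\,(\dot u-c\dot v)^2+\tfrac12\partial_u^2X_-\,(\dot u+c\dot v)^2 ,
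\end{equation}
and $|\partial_u^2X_\pm|\lesssim M_2$. For the energy $\frac12u^2+e$, both coefficients $\partial_u^2X_\pm$ equal $1$.

A direct computation gives
\[
(v-\lambda)\sigma_\lambda+2\sigma-e_\lambda=(v-\lambda)A,\qquad A=2\lambda^3vh''+4a+4b\lambda(v+\lambda).
\]
Since $\lambda_t=u/r$ and $\lambda_r=(v-\lambda)/r$, smooth solutions of \eqref{rad} satisfy $(r^2\eta)_t+(r^2q)_r=rG$, where
\begin{equation}\label{G}
G=u\eta_\lambda+(v-\lambda)(q_\lambda+A\eta_u)+2q .
\end{equation}
To estimate $G$ we introduce
\[
g(v)=1+\int_1^{1+v}(h''-h_\infty)\,dJ,\qquad
\Gamma=P+(1+|u|+v)\big(v^{(1-\gamma)/2}+g(v)\big).
\]
Note that $g(v)=o(v)$ at infinity. By Proposition~\ref{stress}, the sequences $g(v)^2$ and $v^{1-\gamma}$ are locally equi-integrable, and hence so is $\Gamma-P$.

\begin{lemma}\label{source}
For $\lambda\in I$ we have
\begin{align}
\big|\eta_\lambda+\ind_{v>v_1}\,mvq_u\big|&\lesssim M_1\big(v^{(1-\gamma)/2}+g(v)\big),\label{etal}\\
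\big|G-\ind_{v>v_1}\,mv(q-uq_u)\big|&\lesssim M_1\Gamma .\label{Gest}
\end{align}
For $v\ge v_1$ we also have $|q_{u\lambda}|\lesssim M_2v$.
\end{lemma}

\begin{proof}
For a function $\kappa(\lambda)$ put $Z=\partial_\lambda-\kappa v\partial_v$. The pair $(\tilde\eta,\tilde q)=(Z\eta,Zq-\kappa q)$ has data of size $O(M_1)$ at $v_1$. It solves \eqref{pair} with the additional term $f=-(Zc^2-2\kappa c^2)\eta_u$. In terms of this pair, $\eta_\lambda=\tilde\eta-\kappa vq_u$ and
\begin{equation}\label{G2}
G=\kappa v(q-uq_u)+u\tilde\eta+(v-\lambda)\big(\tilde q+(A-\kappa vc^2)\eta_u\big)+(2-\kappa\lambda)q .
\end{equation}

\step1 For $v\le v_1$ choose $\kappa=2/\lambda$, so that $ZJ=0$. The terms containing $h$ cancel from both $Zc^2-2\kappa c^2$ and $A-\kappa vc^2$, and these quantities are bounded. By (c), $|\tilde\eta|+|\tilde q|/c\lesssim M_1$. Now \eqref{etal} and \eqref{Gest} follow from \eqref{first}, $c\lesssim P$ and $vc\lesssim v^{(1-\gamma)/2}$.

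\step2 For $v>v_1$ choose $\kappa=m$. Then
\[
|Zc^2-2mc^2|\lesssim h''-h_\infty+J|h'''|,\qquad |A-mvc^2|\lesssim1+v(h''-h_\infty)\lesssim g(v).
\]
An integration by parts shows that the first right-hand side has integral $O(g(v))$ over $(v_1,v)$. By (c), $|\tilde\eta|+|\tilde q|\lesssim M_1g(v)$, which gives \eqref{etal} and \eqref{Gest}. Applied to $(\eta_u,q_u)$, the same argument with $\kappa=0$ gives $|q_{u\lambda}|\lesssim M_2v$, since $(c^2)_\lambda$ has integral $O(v)$.
\end{proof}

\begin{lemma}[Entropy balance]\label{balance}
The approximate solutions satisfy
\begin{equation}\label{bal}
r^2\partial^\tau\eta+(r^2q)_r=r(G+\Xi)-r^2\mathcal B_\eta/\tau ,
\end{equation}
where $|\mathcal B_\eta|\lesssim M_2d$ and $\Xi\to0$ in $L^1_\loc$. In particular, $\partial^\tau\eta+q_r$ is bounded in $L^1_\loc$, with upper limit $O(M_1+M_2)$ on each compact set.
\end{lemma}

\begin{proof}
Define
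\begin{gather*}
\mathcal B_\eta^n=\eta(U^{n-1},\lambda^n)-\eta(U^n,\lambda^n)+\nabla_U\eta(U^n,\lambda^n)\cdot\Delta U^n,\\
\Xi^n=u^n\int_0^1\Big(\eta_\lambda(U^{n-1},\lambda^{n-1}+s\Delta\lambda^n)-\eta_\lambda(U^n,\lambda^n)\Big)ds .
\end{gather*}
Then \eqref{bal} follows from \eqref{EL} and $\Delta\lambda^n=\tau u^n/r$. The bound on $\mathcal B_\eta$ follows from \eqref{hess} and Taylor's formula. Recall that $d/\tau$ is bounded in $L^1_\loc$ by \eqref{energy}.

To treat $\Xi$, choose a smooth function $\chi(v)$ that vanishes for $v\le v_1$ and equals $1$ for $v\ge v_1+1$. Put $F=-\chi mvq_u$. By \eqref{etal}, the function $\eta_\lambda-F$ is continuous and is dominated by a quantity with equi-integrable square. Since $U-U^\tau\to0$ in measure, its contribution to $\Xi$ tends to zero by Vitali's theorem.

We have $|\nabla_UF|\lesssim1+v$ and $|F_\lambda|\lesssim1+v^2$. The contribution of $F$ to $\|\Xi\|_{L^1}$ is therefore at most
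\[
C\sum_n\tau\|u^n\|_\infty\big(D_n^{1/2}+\tau\|u^n\|_\infty\big)\lesssim\tau^{1/4},
\]
by \eqref{sup}.
\end{proof}

The next identity is a discrete, localized form of the commutator argument of \cite{LW}. Let $j_\ell$ be an even mollifier in $r$, supported in $(-\ell,\ell)$. Put $H_\ell(r)=\ind_{r>0}-\int_{-\infty}^rj_\ell$, so that $|H_\ell|\le1$ and $\|H_\ell\|_1\le2\ell$. Convolutions are taken in $r$ only.

\begin{lemma}\label{pot}
Suppose that $\partial^\tau\eta_i+\partial_rq_i=f_i$ for $i=1,2$, where all functions are integrable and compactly supported, and $\eta_i,q_i$ are bounded. Then
\begin{align*}
\iint(\eta_1q_2-q_1\eta_2^\tau)={}&\iint\big((j_\ell*\eta_1)q_2-(j_\ell*q_1)\eta_2^\tau\big)\\
&-\iint\big((H_\ell*\eta_1)f_2+(H_\ell*f_1)\eta_2^\tau\big).
\end{align*}
\end{lemma}

\begin{proof}
The potential $Y=H_\ell*\eta_1$ satisfies $Y_r=\eta_1-j_\ell*\eta_1$ and $\partial^\tau Y=H_\ell*f_1-(q_1-j_\ell*q_1)$. Test the second equation with $Y$, and use $\iint Y\partial^\tau\eta_2=-\iint(\partial^\tau Y)\eta_2^\tau$.
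\end{proof}

\subsection{Equi-integrability of the pressure}

Fix a smooth even function $\theta_0$ with $0\le\theta_0\le1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $K\ge1$ let $(\theta,\vartheta)$ be the pair generated by $(\theta_0(u/K),0)$ at $v_1$. Let $N_K$ be the closed set of states with $|u|+\sup_{\lambda\in I}|\xi|\ge K$. These sets decrease to the empty set. By (a), $(\theta,\vartheta)=(1,0)$ outside $N_K$. The following lemma is proved in the Appendix.

\begin{lemma}\label{decay}
Let $v_1=1$. For $v\le1$ and $\lambda\in I$ we have $|u\vartheta|\lesssim P$, uniformly in $K$. For fixed $K$,
\[
\sup_{u\in\R,\ \lambda\in I}\big(|\theta|+|u\vartheta|/P\big)\longrightarrow0\qquad\text{as }v\to0 .
\]
\end{lemma}

\begin{proposition}\label{press}
The sequences $P$ and $\Gamma$ are locally equi-integrable.
\end{proposition}

\begin{proof}
Let $v_1=1$ and $\chi\in C_c^\infty((0,\infty)\times(0,1))$. We apply Lemma~\ref{pot} with $\ell=1$ and
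\[
(\eta_1,q_1)=\chi\,(1-\theta,-\vartheta),\qquad(\eta_2,q_2)=\chi\,(u,-\sigma).
\]

\step1 The norms $\sup_t\|\eta_2\|_{L^1}$, $\|q_2\|_{L^1}$ and $\|f_2\|_{L^1}$ are bounded, by \eqref{EL} and Proposition~\ref{stress}. The function $1-\theta$ is bounded uniformly in $K$ and vanishes outside $N_K$, and its data satisfy $M_1+M_2\lesssim1/K$. By tightness, \eqref{first} and Lemma~\ref{balance},
\[
\lim_{K\to\infty}\limsup_{\delta\to0}\Big(\sup_t\|\eta_1\|_{L^1}+\|q_1\|_{L^1}+\|f_1\|_{L^1}\Big)=0 .
\]
The right-hand side in Lemma~\ref{pot} therefore vanishes in the same iterated limit.

We may replace $\eta_2^\tau$ by $\eta_2$ on the left-hand side. Indeed, $|\vartheta|\lesssim(1+|\sigma|)/K$. By \eqref{sup} and the bound $\sum_n\tau\|\sigma^n\|_1\lesssim1$, the error is at most
\[
\frac CK\sum_n\tau\big(1+\|\sigma^n\|_\infty\big)\big(D_n^{1/2}+\tau\big)\lesssim\frac1K .
\]
With $\mathcal T=-\sigma(1-\theta)+u\vartheta$, we conclude that
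\begin{equation}\label{T}
\lim_{K\to\infty}\limsup_{\delta\to0}\Big|\iint\chi^2\mathcal T\Big|=0 .
\end{equation}

\step2 By Lemma~\ref{decay} and \eqref{basic}, there is $\eps_K>0$ such that $\mathcal T\gtrsim P$ for $v\le\eps_K$. For $v\ge\eps_K$ we have $|\mathcal T|\lesssim(P+v+|u|)\ind_{N_K}$. Both constants are independent of $K$.

For fixed $K$, the function $(P+v+|u|)\ind_{N_K}\ind_{v\ge\eps_K}$ is upper semicontinuous and is equi-integrable along the sequence. The upper limit of its integral against $\chi^2$ is thus at most $\iint\chi^2\av{(P+v+|u|)\ind_{N_K}}$. This tends to zero as $K\to\infty$, by \eqref{moments}. Now \eqref{T} gives
\[
\lim_{K\to\infty}\limsup_{\delta\to0}\iint\chi^2P\,\ind_{v\le\eps_K}=0 .\qedhere
\]
\end{proof}

\subsection{Equi-integrability of the hoop stress}

If $m>0$, the hoop stress grows like $v^2$, which is the growth of the energy. In this case the leading term in \eqref{Gest} has a sign for suitable entropies. A mechanism of this kind was used by Zhang and Zheng \cite{ZZ} for the variational wave equation.

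\begin{proposition}\label{hoop}
If $m>0$, then $v^2$ is locally equi-integrable. In all cases $\sigma$, $e_\lambda$, and the functions $\eta,q,G$ of any generated pair are locally equi-integrable.
\end{proposition}

\begin{proof}
Assume $m>0$, and choose $v_1$ so large that $\eps_1\le1/10$. Let $(\eta,q)$ be generated at $v_1$ by $\omega=0$ and $\psi(u)=u-\int_0^u\theta_0(s/K)\,ds$. Then $M_1\le1$ and $M_2\lesssim1/K$, and $\eta,q,G$ vanish outside $N_K$.

\step1 Write $(\eta,q)=(u,\sigma(v_1,\lambda)-\sigma)-(\eta^*,q^*)$. The pair $(\eta^*,q^*)$ has data of size $O(K)$, and its $u$-derivative is $(\theta,\vartheta)$. For $v>v_1$, properties (a) and (b) give
\[
|q^*|\lesssim K,\qquad|\vartheta|\le\tfrac12(1+2\eps_1)(1+\eps_1)c_\infty,
\]
and $|u|\le(1+\eps_1)c_\infty v+2K$ on the support of $\vartheta$. Therefore
\[
q-uq_u=\sigma(v_1,\lambda)-\sigma-q^*+u\vartheta\le-\tfrac14c_\infty^2v+CK .
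\]
By \eqref{Gest}, there are constants $c_0,C_0>0$, independent of $K$, such that
\begin{equation}\label{Gsign}
c_0v^2\ind_{v\ge C_0K}\le-G+C\big(\Gamma+\min\{u^2+v^2,K^2\}\big)\ind_{N_K} .
\end{equation}
Here we used that $K\lesssim|u|+v$ on $N_K\cap\{v>v_1\}$.

\step2 Test \eqref{bal} with a nonnegative $\chi\in C_c^\infty((0,\infty)\times(0,1))$. By \eqref{hess}, we have $|\eta|\lesssim(u^2+e)/K$ for large $K$. Also $|q|\lesssim(v+P)\ind_{N_K}$ and $|\mathcal B_\eta|\lesssim d/K$. Proposition~\ref{press} then shows that
\[
\lim_{K\to\infty}\limsup_{\delta\to0}\Big|\iint\chi rG\Big|=0 .
\]
The integral of the last term in \eqref{Gsign} has the same iterated limit, by Proposition~\ref{press} and \eqref{moments}. Hence $v^2$ is locally equi-integrable.

\step3 If $m\equiv0$, then $b=h_\infty=0$, and $e_\lambda=o(v^2)$ as $v\to\infty$. In both cases the remaining claims follow from \eqref{basic}, \eqref{first}, \eqref{Gest} and the bound $|\eta|\lesssim1+|u|+v+P$.
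\end{proof}

\subsection{The commutation relation}

\begin{proposition}\label{comm}
For a.e.\ $(t,r)$, the measure $\nu_{(t,r)}$ satisfies
\begin{equation}\label{tartar}
\av{\eta_1q_2-\eta_2q_1}=\av{\eta_1}\av{q_2}-\av{\eta_2}\av{q_1}
\end{equation}
for all pairs generated at $v_1=1$ by data in $C_c^\infty(\R)$. Here the pairs are evaluated at the limit value $\lambda(t,r)$.
\end{proposition}

\begin{proof}
By (b), such pairs satisfy $|\eta_i|\lesssim1$ and $|q_i|\lesssim c\lesssim1+P$. Multiply both pairs by a test function $\chi$ and apply Lemma~\ref{pot}. By Lemma~\ref{balance}, its last integral is $O(\ell)$ uniformly in $\delta$.

The fluxes are equi-integrable and $\eta_2-\eta_2^\tau\to0$ in measure, so the time shifts disappear in the limit. For fixed $\ell$, the functions $j_\ell*(\chi\eta_i)$ are bounded, Lipschitz in $r$, and have $\partial^\tau$ bounded in $L^1$. They therefore converge in measure. Moving $j_\ell$ from $q_1$ to $\eta_2$, we can pass to the limit $\delta\to0$ in the first integral on the right.

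Letting $\ell\to0$ gives \eqref{tartar} integrated against $\chi^2$. We apply this to a countable set of data that is uniformly dense. Then (b) and $\av c<\infty$ give \eqref{tartar} for all data, outside a single null set.
\end{proof}

\section{Strong convergence and existence of solutions}\label{S3}

\subsection{Collapse of the Young measure}

\begin{theorem}[Reduction]\label{red}
Fix $\lambda>0$. Let $\nu$ be a probability measure on $(0,\infty)\times\R$ with $\av c<\infty$. Suppose that \eqref{tartar} holds for all pairs generated at $v_1=1$ by data in $C_c^\infty(\R)$. Then $\nu$ is a Dirac mass.
\end{theorem}

We first show that this implies the main result.

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{comm} and Theorem~\ref{red}, a subsequence of $(v^\delta,u^\delta)$ converges a.e.\ to $(v,u)=(w_r,w_t)$, and $v>0$. Fatou's lemma and \eqref{energy} give the energy inequality. Fatou's lemma and Proposition~\ref{stress} give $(|\sigma|+|e_\lambda|)r^2\in L^1((0,T)\times(0,1))$. The initial and boundary values of $w$ are preserved by the uniform convergence.

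\step1 By Proposition~\ref{hoop} we can pass to the limit in \eqref{EL}. We obtain
\begin{equation}\label{weak}
\iint\big(u\varphi_t-\sigma\varphi_r-e_\lambda\varphi/r\big)r^2\,dr\,dt+\int u_0\,\varphi(0,\cdot)\,r^2\,dr=0
\end{equation}
for all $\varphi\in C_c^1([0,\infty)\times(0,1))$.

Given $\Phi$ as in Definition~\ref{def}, let $\varphi(t,r)$ be the spherical mean of $\Phi\cdot\bx/r$. Then $\varphi$ is Lipschitz and $|\varphi|\lesssim r$. Cutting it off near $r=0$ keeps $\varphi_r$ and $\varphi/r$ bounded, so \eqref{weak} holds for this $\varphi$ by dominated convergence. The spherical mean of $DW(\nabla\by):\nabla\Phi$ is $\sigma\varphi_r+e_\lambda\varphi/r$. This proves the second condition of Definition~\ref{def}.

\step2 Let $O$ be a relatively compact open set on which $u$, $v$ and $1/v$ are bounded. Take $\omega=0$ and $0\le\psi''\le1$, with $\psi''$ compactly supported and $\psi=u^2/2$ on a large interval. By (b) and \eqref{hess}, $\mathcal B_\eta\ge-\eps_1d$. Let $\mu$ be a weak limit of the measures $r^2d/\tau$. Passing to the limit in \eqref{bal} gives
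\begin{equation}\label{almost}
(r^2\eta)_t+(r^2q)_r\le rG+\eps_1\mu .
\end{equation}
If the interval is large enough, then by (a), near the values that the solution takes in $O$,
\[
(\eta,q)=(\tfrac12u^2+e,-\sigma u)-\big(e(v_1,\lambda)+\sigma(v_1,\lambda)(v-v_1),\,-\sigma(v_1,\lambda)u\big).
\]
For the first pair on the right, $G=0$. The second pair has $\eta_u=0$, so it satisfies $(r^2\eta)_t+(r^2q)_r=rG$ for every smooth $w$. By mollification the same is true for our $w$, which is locally Lipschitz in $O$. Thus \eqref{almost} says that the left-hand side of \eqref{locen} is at most $\eps_1\mu$ in $O$. Letting $v_1\to\infty$ proves \eqref{locen}.

\step3 If $b>0$, then $\int\lambda^4r^2\,dr<\infty$, which forces $w(t,0+)=0$. If $h$ is superlinear, then \eqref{jensen} gives $w^3=r^3\lambda^3\to0$ as $r\to0$.
\end{proof}

It remains to prove Theorem~\ref{red}.

\subsection{Entropies supported in a half-plane}

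Let $v_1=1$. We use the Riemann invariants $z_\pm=\xi\pm u$, which map the state space onto $\R^2$. We regard $\beta$ and $c$ as functions of $\xi=(z_++z_-)/2$. With $Y_\pm=\sqrt c\,X_\pm$, the system \eqref{X} becomes
\begin{equation}\label{Y}
\partial_{z_-}Y_+=\tfrac12\beta Y_-,\qquad\partial_{z_+}Y_-=\tfrac12\beta Y_+ .
\end{equation}
For two pairs we have
\begin{equation}\label{wedge}
2(\eta_1q_2-\eta_2q_1)=Y^1_-Y^2_+-Y^1_+Y^2_- .
\end{equation}

\begin{lemma}\label{kernel}
There are functions $R_\pm(s;z_+,z_-)$ that vanish for $z_+<s$, are continuous on $\{z_+\ge s\}$, and satisfy
\[
0\le R_\pm\lesssim\sqrt c,\qquad R_-(z_+;z_+,z_-)=\tfrac12\beta .
\]
For every $F\in C_c(\R)$, the functions
\begin{equation}\label{YF}
Y_+=F(z_+)+\int F(s)R_+(s)\,ds,\qquad Y_-=\int F(s)R_-(s)\,ds
\end{equation}
solve \eqref{Y}. The relation \eqref{tartar} holds for any two pairs of this form.
\end{lemma}

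\begin{proof}
On $\{z_+\ge s\}$ we solve
\[
R_+=\int_{-\infty}^{z_-}\tfrac12\beta R_-\,dz_-',\qquad
R_-=\tfrac12\beta\Big(\frac{s+z_-}2\Big)+\int_s^{z_+}\tfrac12\beta R_+\,dz_+'
\]
by iteration. Let $\Lambda(\xi)=\int_{-\infty}^\xi\beta=\frac12\log(c/c_\infty)$. The $n$th term of the resulting series is continuous and lies between $0$ and $\|\beta\|_\infty\Lambda^n/n!$. This gives the stated properties of $R_\pm$, and \eqref{Y} follows by differentiation.

The functions $X_\pm$ corresponding to \eqref{YF} are bounded and continuous. Approximate their traces on $v=1$ by $C_c^\infty$ data, boundedly and locally uniformly. By (a) and (b), the generated solutions converge boundedly and pointwise to $X_\pm$. Since $\av c<\infty$, the relation \eqref{tartar} passes to the limit.
\end{proof}

\subsection{Proof of the reduction theorem}

For three pairs put $B_{ij}=\av{\eta_iq_j-\eta_jq_i}$. Then \eqref{tartar} implies the cyclic identity of \cite{CL,LW},
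\begin{equation}\label{cyc}
B_{12}\av{\eta_3}=B_{13}\av{\eta_2}-B_{23}\av{\eta_1}.
\end{equation}
We keep the third pair fixed and support it away from the singularities of the other two. No products of singular distributions then arise.

Suppose that $z_+$ is not $\nu$-a.e.\ constant. Then there are $s_0\in\R$ and nonnegative functions $\chi\in C_c(-\infty,s_0)$ and $F_3\in C_c(s_0,\infty)$ with $\av{\chi(z_+)}>0$ and $\av{F_3(z_+)}>0$. The pair associated with $F_3$ by \eqref{YF} vanishes for $z_+\le s_0$, and $\av{\eta_3}>0$.

Let $\rho_\eps\ge0$ be continuous, supported in $[0,\eps]$, with integral one. For $s$ in the support of $\chi$ and small $\eps$, take
\[
F_1=\rho_\eps(\cdot-s),\qquad F_2=\rho_\eps(\cdot-s-\eps).
\]
For a function $f$ of $s$, write $f^\eps(s)=\int\rho_\eps(s'-s)f(s')\,ds'$. We multiply \eqref{cyc} by $\chi(s)$, integrate in $s$, and let $\eps\to0$.

\step1 Consider the right-hand side. Since $F_1$ and $F_2$ are supported to the left of $s_0$, formula \eqref{wedge} gives $B_{13}=p^\eps(s)$ and $B_{23}=p^\eps(s+\eps)$, where
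\[
p(s)=\tfrac12\av{R_-(s)Y^3_+-R_+(s)Y^3_-}.
\]
For $s<s_0$ the integrand is continuous in $s$, and it is bounded by $Cc$. So $p$ is continuous on $(-\infty,s_0)$.

Write $\av{\eta_1}=n_\eps(s)$, so that $\av{\eta_2}=n_\eps(s+\eps)$. We have $0\le n_\eps(s)\lesssim1+\av{\rho_\eps(z_+-s)}$, and hence $n_\eps$ is bounded in $L^1_\loc$. After a shift of the variable, the integral of the right-hand side equals
\[
\int\big(\chi(s-\eps)p^\eps(s-\eps)-\chi(s)p^\eps(s+\eps)\big)\,n_\eps(s)\,ds .
\]
This tends to zero by uniform continuity.

\step2 On the left-hand side, \eqref{wedge} gives
\begin{align*}
2B_{12}={}&\av{R_-^\eps(s)\,\rho_\eps(z_+-s-\eps)}-\av{\rho_\eps(z_+-s)\,R_-^\eps(s+\eps)}\\
&+\av{R_-^\eps(s)R_+^\eps(s+\eps)-R_+^\eps(s)R_-^\eps(s+\eps)}.
\end{align*}
The second term vanishes, because $R_-(s')=0$ for $s'>z_+$. In the third term, the integrand is bounded by $Cc$ and tends to zero whenever $s\ne z_+$. Its integral against $\chi(s)\,ds$ therefore tends to zero.

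In the first term, only values $R_-(s')$ with $z_+-2\eps\le s'\le z_+$ occur. By Lemma~\ref{kernel} and dominated convergence, its integral against $\chi(s)\,ds$ tends to $\frac12\av{\chi(z_+)\beta}$.

\medskip
We conclude that $\av{\chi(z_+)\beta}\av{\eta_3}=0$. This is impossible, since $\beta>0$. Hence $z_+$ is constant $\nu$-a.e. The symmetry $(u,q)\mapsto(-u,-q)$ gives the same conclusion for $z_-$, so $\nu$ is a Dirac mass.\qed

\appendix
\section{Decay of entropies under compression}

We prove Lemma~\ref{decay}, using a Lyapunov function with a cross term as in \cite{SK}. Throughout, $v\le1$, so that $\xi\ge0$. Primes denote derivatives in $\xi$, and $c_1>0$ is a constant that may decrease from line to line.

Put $\alpha=v^{(\gamma-1)/2}$. By \eqref{hyp}, uniformly for $\lambda\in I$,
\[
\beta\approx\alpha\le1,\qquad|\alpha'|\lesssim\alpha,\qquad\int_0^\xi\alpha\approx\log(1/v).
\]
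Let $\hat\theta_K(k)=K\hat\theta_0(Kk)$. The Fourier transforms in $u$ of $\theta$ and $\vartheta/c$ are $\hat\theta_KS_1$ and $i\hat\theta_KS_2$, where
\begin{equation}\label{ode}
S_1'=-kS_2,\qquad S_2'=kS_1-2\beta S_2,\qquad(S_1,S_2)(0)=(1,0).
\end{equation}

\step1 Let $\varrho=k^2/(1+k^2)$ and
\[
\mathcal L=S_1^2+S_2^2-\frac{\eps k\alpha}{1+k^2}S_1S_2 .
\]
For any real solution of the differential equations in \eqref{ode},
\[
\mathcal L'=-4\beta S_2^2+\eps\varrho\alpha(S_2^2-S_1^2)+\frac{\eps k}{1+k^2}(2\beta\alpha-\alpha')S_1S_2 .
\]
For small fixed $\eps$, Young's inequality gives $\mathcal L\approx S_1^2+S_2^2$ and $\mathcal L'\le-c_1\varrho\alpha\mathcal L$. Hence $|S_1|+|S_2|\lesssim v^{c_1\varrho}$. By Fourier inversion and dominated convergence,
\begin{equation}\label{unif}
\sup_{u,\lambda}\big(|\theta|+|\vartheta|/c\big)\to0\qquad\text{as }v\to0 .
\end{equation}

\step2 Let $\gamma>1$. Then $(1+\xi)c\lesssim P$. By (a), (b) and \eqref{first}, we have $|\vartheta|\lesssim\min\{P/K,c\}$, and $|u|\le\xi+2K$ on the support of $\vartheta$. This gives $|u\vartheta|\lesssim P$. Together with \eqref{unif}, it also gives $|u\vartheta|/P\to0$.

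\step3 Let $\gamma=1$. Then $\alpha=1$, $\beta\approx1$ and $c\approx P$, and Step 1 gives $|S_1|+|S_2|\lesssim e^{-c_1\varrho\xi}$. The second equation in \eqref{ode} improves this to
\[
|S_2|\lesssim\min\{|k|,1\}\,e^{-c_1\varrho\xi}.
\]
Put $T_1=\partial_kS_1$ and $T_2=\partial_kS_2-S_2/k$. These functions vanish at $\xi=0$ and satisfy
\[
T_1'=-kT_2-2S_2,\qquad T_2'=kT_1-2\beta T_2 .
\]
Step 1 and Duhamel's formula give $|T_1|+|T_2|\lesssim\min\{|k|,1\}\,\xi e^{-c_1\varrho\xi}$. For $|k|\le1$, the second equation improves this to $|T_2|\lesssim k^2\xi e^{-c_1\varrho\xi}$. Hence $|\partial_kS_2|\lesssim e^{-c_1\varrho\xi}$ for all $k$, and
\[
\frac{|u\vartheta|}c\lesssim\int\big|\partial_k(\hat\theta_KS_2)\big|\,dk
\lesssim\int\big(|k\,\partial_k\hat\theta_K|+|\hat\theta_K|\big)e^{-c_1\varrho\xi}\,dk .
\]
The last integral is bounded independently of $K$. For fixed $K$, it tends to zero as $\xi\to\infty$.\qed

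\end{document}
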